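# Existence of localized black holes in AdS₅×S⁵ and other Freund–Rubin vacua

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that type IIB supergravity has static black holes that are asymptotic to AdS₅×S⁵ and have horizon $S^8$, localized at a point of the five-sphere. Such solutions were predicted in 1998 and have been known only numerically or in approximation. More generally, we construct localized black holes in every Breitenlohner–Freedman stable Freund–Rubin vacuum $\mathrm{AdS}_{n+1}\times K^q$ with $n\ge3$ and $q\ne3$, assuming no symmetry of $K$. For spheres we also obtain static solutions with any number of horizons, and the "black belts" conjectured by Dias, Santos and Way. Consequently, one edge conformal infinity can have arbitrarily many topologically distinct supergravity fillings.

## 1. Introduction

Graham and Kantor [GK] proposed edge metrics as the setting for the geometric problems of the AdS/CFT correspondence. An edge metric has to resemble the product of a conformally compact space and a compact space only at infinity. This leaves room for solutions that are far from products in the interior, and localized black holes are the basic predicted example.

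### The equations

Fix $n\ge3$ and $q\ge2$ with $q\neq3$, and put
$$D=n+1+q,\qquad \Lambda=\frac{n^2}{q-1}.$$
For a Riemannian metric $g$ and an $(n+1)$-form $E$ on a $D$-manifold, set $(E\circ E)(X,Y)=\langle\iota_XE,\iota_YE\rangle$. We study
$$\mathcal R(g,E):=\operatorname{Ric}_g+(n+\Lambda)E\circ E-\Lambda|E|^2g=0,\qquad dE=0,\qquad d^*E=0.\tag{1}$$

Let $(K^q,g_K)$ be closed and connected, with $\operatorname{Ric}=\Lambda g_K$. Let $H=(\mathbb R/\beta\mathbb Z)\times\mathbb H^n$ carry the hyperbolic metric
$$g_H=V^2d\tau^2+d\rho^2+\sinh^2\!\rho\;g_{S^{n-1}},\qquad V=\cosh\rho,$$
where $\rho$ is the distance from a point $o\in\mathbb H^n$. The *Freund–Rubin vacuum* $g_0=g_H+g_K$, $E_0=\mathrm{vol}_H$ solves (1). In the coordinate $x=2e^{-\rho}$, $g_0$ is an edge metric in the normal form of [GK].

We call $K$ *stable* if its Lichnerowicz Laplacian satisfies the Breitenlohner–Freedman bound
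$$\Delta_K-2\Lambda\ge -n^2/4\quad\text{on transverse traceless (TT) tensors.}$$
Round spheres are stable. So is every manifold with a real Killing spinor, and in particular every simply connected Sasaki–Einstein manifold [GHP, §4.3].

A *filling of period $\beta$* is a complete smooth solution $(M,g,E)$ of (1) such that $M$ agrees with $H\times K$ outside a compact set, and $g-g_0$ and $E-E_0$ are $O(V^{-n/2})$ together with two covariant derivatives. It is *static* if the $O(2)$ action on $\tau$ extends to an isometric action on $M$ that multiplies $E$ by the determinant. Its *horizons* are the components of the fixed set of $SO(2)$.

### Results

**Theorem 1.** *Let $K$ be stable. For every sufficiently small $\varepsilon>0$ there is a static filling of period $4\pi\varepsilon/(D-3)$ with exactly one horizon, diffeomorphic to $S^{D-2}$. It is localized at a point $y_\varepsilon\in K$, in the following sense. As $\varepsilon\to0$, $g-g_0\to0$ uniformly outside any tube of fixed radius about $S^1\times\{(o,y_\varepsilon)\}$, while near the horizon $\varepsilon^{-2}g$ converges to the $D$-dimensional Riemannian Schwarzschild metric.*

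**Theorem 2.** *(a) Let $K$ be stable and let $\mathcal P\subset K$ be finite. Suppose that for each $y\in\mathcal P$, the group of isometries preserving $\mathcal P$ and fixing $y$ fixes no nonzero vector of $T_yK$. Then for all small $\varepsilon$ there is a static filling of period $4\pi\varepsilon/(D-3)$ with one horizon $S^{D-2}$ localized at each point of $\mathcal P$. It is invariant under the isometries of $K$ that preserve $\mathcal P$.*

*(b) Let $K=S^q$ and $1\le p\le q-1$. For every sufficiently small period there is a static filling with horizon $S^p\times S^{D-2-p}$, localized along a great sphere $S^p\subset S^q$.*

Part (a) applies to $J$ equally spaced points on a great circle of $S^q$, for every $J\ge1$. The resulting $M$ is obtained from $H\times S^q$ by surgery on $J$ parallel circles, so $b_2(M)=b_2(S^q)+J-1$. This gives:

**Corollary 3.** *For every $J$ and all sufficiently small $\beta$, the edge infinity $S^1_\beta\times S^{n-1}\times S^q$ has at least $J$ pairwise non-homeomorphic fillings.*

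### Relation to supergravity

Away from the horizons our solutions have the form $g=\mathcal N^2d\tau^2+\gamma$ and $E=d\tau\wedge\mathcal E$, with $E$ decomposable. Substituting $\tau=it$ shows that
$$\mathbf g=-\mathcal N^2dt^2+\gamma,\qquad F=\sqrt{2(n+\Lambda)}\;dt\wedge\mathcal E$$
solve
$$\operatorname{Ric}=\tfrac12\Big(F\circ F-\tfrac{n}{D-2}|F|^2\mathbf g\Big),\qquad dF=d{*F}=0 .$$
Smoothness of $(g,E)$ at a horizon gives the usual smooth extension across a bifurcate Killing horizon of temperature $1/\beta$.

Take $K$ oriented. For $(n,q)=(4,5)$, the pair $(\mathbf g,F+*F)$ solves type IIB supergravity. For $(3,7)$ and $(6,4)$, the pairs $(\mathbf g,F)$ and $(\mathbf g,*F)$ respectively solve eleven-dimensional supergravity; the Chern–Simons term vanishes because the 4-form is decomposable. For $(6,4)$, the pair $(g,6{*E})$ also solves the Riemannian system studied in [Ka, Z].

On AdS₅×S⁵ and AdS₇×S⁴ our decay rate is the usual source-free boundary condition. On AdS₄×S⁷, where the lightest scalars admit two boundary conditions, it selects the faster decay. We make no claim about large black holes, dynamical stability, or $C^\infty$ regularity at infinity.

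### Previous work

Products of Poincaré–Einstein metrics with $K$ solve (1); these include the Hawking–Page black holes and the metrics of [GL]. Kantor [Ka] and Zhu [Z] studied non-product solutions on $B^7\times S^4$ close to the vacuum.

Localized black holes in AdS₅×S⁵ were predicted in [BDHM, PR]. Dias, Santos and Way found the single black hole numerically [DSW2]. They conjectured the double black hole and the $S^4\times S^4$ black belt in [DSW1]. I know of no earlier existence proof for any of these.

The closest rigorous results are those of LeFloch–Rozoy [LR] and McCormick [Mc]. They glue small static black holes into de Sitter and Schwarzschild–de Sitter space. These are four-dimensional, axisymmetric vacuum problems on compact regions.

Our proof follows the same general gluing scheme, with three additional ingredients.

1. On the vacuum, the linearized operator is a coupled edge system. For AdS₅×S⁵ it has a double indicial root at the critical weight. We invert it by an exact triangular reduction (§3).
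2. We give a short proof that Schwarzschild is statically nondegenerate in all the dimensions needed (§4).
3. For general $K$, we find the position of the black hole as a critical point of a renormalized action (§6).

## 2. Symmetry and gauge

Throughout, $\Delta=\nabla^*\nabla+\text{curvature}$ is the Lichnerowicz Laplacian; on forms it is the Hodge Laplacian. We identify vectors with 1-forms and write
$$\hat h=h-\tfrac12(\operatorname{tr}h)g,\qquad B_gh=-\operatorname{div}\hat h,\qquad P_g=\nabla^*\nabla-\operatorname{Ric}.$$
We use the standard identities $2\operatorname{Ric}'_g(h)+\mathcal L_{B_gh}\,g=\Delta h$ and $B_g\mathcal L_Xg=P_gX$.

If $dE=0$, then $\operatorname{div}(E\circ E)=\frac12d|E|^2-\langle d^*E,\iota_\bullet E\rangle$. Since $B_g\operatorname{Ric}=0$ and $\Lambda(q-1)=n^2$, it follows that
$$B_g\mathcal R=(n+\Lambda)\langle d^*E,\iota_\bullet E\rangle.\tag{2}$$

The group $G=O(2)\times O(n)$ acts on all our manifolds. **From now on, metrics, symmetric tensors and vector fields are $G$-invariant unless stated otherwise. We write $E=dA$, where the $n$-form $A$ transforms by $\det\otimes\det$.**

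Let $\omega$ be the volume form of $S^{n-1}$. The generic isotropy group is $O(1)\times O(n-1)$, so any form transforming by $\det\otimes\det$ is divisible by $d\tau\wedge\omega$. Hence $A=\phi\,d\tau\wedge\omega$, and the $(n-1)$-form $d^*A$ vanishes for every invariant metric. Thus $d^*dA=\Delta A$, and $A$ needs no gauge fixing. The vacuum potential is
$$A_0=\tfrac1n\sinh^n\!\rho\;d\tau\wedge\omega,\qquad |A_0|=\tfrac1n\tanh\rho.$$

Given a reference pair $(\bar g,\bar A)$ and $U=(h,a)$, put $g=\bar g+h$, $A=\bar A+a$, and $\xi=B_{\bar g}h$, with the index of $\xi$ raised by $g$. Define
$$\mathcal F(U)=\big(2\mathcal R(g,dA)+\mathcal L_\xi g,\ d_g^*dA\big).$$
Its linearization at $0$ is $\Delta$ plus lower-order terms involving $d\bar A$. By (2),
$$\mathcal F(U)=(Z,0)\quad\Longrightarrow\quad B_g\mathcal R=0\ \text{ and }\ P_g\xi=B_gZ.\tag{3}$$

## 3. Linear theory on the vacuum

Fix $\alpha\in(0,1)$ and write $C^{i,\alpha}_\gamma=V^{-\gamma}C^{i,\alpha}$. All tensors are independent of $\tau$, and we compute Hölder norms with the circle unwrapped. Nothing in this section therefore depends on $\beta$.

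Let $L_0=\mathcal F'(0)$ for the reference pair $(g_0,A_0)$, and let $P_0=P_{g_0}$.

**Proposition 4.** *For sufficiently small $\delta>0$ and $\mu=n/2+\delta$, the following hold.*

*(i) $P_0:C^{3,\alpha}_\gamma\to C^{1,\alpha}_\gamma$ is an isomorphism for $\gamma=n/2$ and $\gamma=\mu$.*

*(ii) For each $F\in C^{1,\alpha}_\mu$ there is a unique $U\in C^{3,\alpha}_{n/2}$ with $L_0U=F$.*

*(iii) We have $U-U^\flat\in C^{2,\alpha}_\mu$, where $U^\flat$ is a sum of fixed $O(V^{-n/2})$ tensors on $H$ multiplied by $Y$, $dY$, $Yg_K$ or $T$. Here $Y$ is a function on $K$ with $\Delta_KY=\frac34n^2Y$, and $T$ is a TT tensor on $K$ with $(\Delta_K-2\Lambda)T=-\frac14n^2T$.*

*All of $U$, $Y$, $T$ and $U-U^\flat$ depend linearly and boundedly on $F$.*

### 3.1 Equations on $H$

**Lemma 5.** *Let $\mathcal D$ be either $\Delta_H+c$ on invariant functions or 1-forms, with $c>-n^2/4$, or $\Delta_H+2n+c$ on invariant symmetric tensors, with $c\ge0$. Then $\mathcal D:C_\gamma^{i+2,\alpha}\to C_\gamma^{i,\alpha}$ is an isomorphism for $\gamma$ near $n/2$.*

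*For a function $f\in C^{i,\alpha}_\mu$, the equation $(\Delta_H-n^2/4)\phi=f$ has a unique solution in $C^{i+2,\alpha}_{n/2}$. This solution lies in $\mathbb RV^{-n/2}+C^{i+2,\alpha}_\mu$.*

*Proof.* Direct calculation gives
$$\Delta_HV^{-\gamma}=\big(\gamma(n-\gamma)+\gamma^2V^{-2}\big)V^{-\gamma}.\tag{4}$$
An invariant 1-form is $\phi\,d\rho$, and
$$\Delta_H(\phi\,d\rho)=\Big(\Delta_H\phi+\Big(\frac{n-1}{\sinh^2\rho}-\frac1{\cosh^2\rho}\Big)\phi\Big)d\rho,$$
where the potential is nonnegative. On symmetric tensors, $(\Delta_H+2n)k=\nabla^*\nabla k-2k+2(\operatorname{tr}k)g_H$, and $-2>-n^2/4$.

So in every case $(\Delta_H+c')|\phi|\le|\mathcal D\phi|$ wherever $\phi\ne0$, for some $c'>-n^2/4$. By (4), $V^{-\gamma}$ is a strict supersolution for $\gamma$ near $n/2$. As in [GL], solving Dirichlet problems on $\{\rho\le R\}$ and letting $R\to\infty$ gives existence with the required bound. Comparison with $V^{-\gamma'}$, for $\gamma'$ slightly less than $\gamma$, gives uniqueness.

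In the borderline case, (4) gives, for small $\delta$,
$$(\Delta_H-n^2/4)\big(V^{-n/2}-\tfrac12V^{-\mu}\big)\ge\tfrac12\delta^2V^{-\mu}.$$
This barrier yields a solution $\phi=V^{-n/2}\psi$ with $\psi$ bounded. With $\varpi=\tanh^{n-1}\rho$, the equation reads
$$(\varpi\psi')'=\varpi\big(\tfrac{n^2}4V^{-2}\psi-V^{n/2}f\big)=O(V^{-\delta}).$$
So $\varpi\psi'$ has a limit, which must be zero because $\psi$ is bounded. Hence $\psi=\text{const}+O(V^{-\delta})$. If $f=0$ and $\psi(0)>0$, then $\varpi\psi'$ is positive and increasing, so $\psi$ is unbounded. This proves uniqueness. Schauder estimates supply the derivative bounds. ∎

### 3.2 The linearized system

Write $h=k+m+l$ for the $HH$, mixed and $KK$ parts of $h$. Write $a=\iota_b\mathrm{vol}_H$; by symmetry, $b$ is a multiple of $\partial_\rho$. Put
$$s=\operatorname{tr}k,\qquad t=\operatorname{tr}l,\qquad l^\circ=l-\tfrac tqg_K,\qquad u=\operatorname{div}_Hb-\tfrac s2.$$
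The first variations of $|E|^2$ and $E\circ E$ are $2u$ and $2ug_H+k+d_Kb$, where $d_Kb$ is regarded as a mixed tensor. Up to orientation, the first variation of $*E$ is
$$(u+\tfrac t2)\,\mathrm{vol}_K+\sum_ie^i\wedge\iota_{(m-d_Kb)(e_i)}\mathrm{vol}_K,$$
where $e_i$ is an orthonormal frame of $H$. Therefore $L_0U=(f,\iota_j\mathrm{vol}_H)$, with
$$\begin{aligned}
f_{HH}&=(\Delta+2n)k+4nu\,g_H, & f_{HK}&=(\Delta-2\Lambda)m+2(n+\Lambda)d_Kb,\\
f_{KK}&=(\Delta-2\Lambda)l-4\Lambda u\,g_K, & j&=\Delta b+\tfrac12d_H(s-t)+\operatorname{div}_Km .
\end{aligned}\tag{5}$$
The components of $Bh$ are
$$(Bh)_H=-\operatorname{div}_Hk-\operatorname{div}_Km+\tfrac12d_H(s+t),$$
$$(Bh)_K=-\operatorname{div}_Hm-\operatorname{div}_Kl+\tfrac12d_K(s+t).$$
The following identities hold for every $U$. The first is the linearization of (2), and the other two follow by substitution.
$$P_0Bh=Bf-2(n+\Lambda)j,\tag{6}$$
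$$\Delta(u+\tfrac t2)-\tfrac{q-1}q\Delta_Kt=\operatorname{div}_Hj+\operatorname{div}_K(Bh)_K+\operatorname{div}_K\operatorname{div}_Kl^\circ,\tag{7}$$
$$\Delta b=j+(Bh)_H+\operatorname{div}_Hk-d_Hs.\tag{8}$$

### 3.3 Proof of Proposition 4

Because $K$ is Einstein, $\Delta_K$ commutes with all the operators above. We treat separately its eigenvalues above and below a large number $\lambda_*$.

**High modes.** Here $\int_K|\nabla U|^2\ge(\lambda_*-C)\int_K|U|^2$. The operator $L_0-\nabla^*\nabla$ has order one and bounded coefficients. Hence $\phi=\int_K|U|^2$ satisfies
$$\Delta_H\phi+(\lambda_*-C')\phi\le\int_K|L_0U|^2.$$
Fix $\lambda_*$ so large that $L_0$ is coercive on these modes and, by (4), $V^{-2\gamma}$ is a strict supersolution for all $\gamma\in[n/2,n/2+1]$.

The Lax–Milgram theorem solves the Dirichlet problems on $\{\rho\le R\}$. The maximum principle and interior estimates then show that $L_0:C^{3,\alpha}_\gamma\to C^{1,\alpha}_\gamma$ is an isomorphism on the high modes. The same argument applies to $P_0$.

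**Low modes.** There are finitely many, and derivatives along $K$ act boundedly on them.

On coclosed 1-forms of $K$ we have $\Delta_K\ge2\Lambda$. On exact 1-forms, Lichnerowicz's eigenvalue estimate gives $\Delta_K\ge q\Lambda/(q-1)$. So on all 1-forms
$$\Delta_K-2\Lambda\ge-\frac{n^2(q-2)}{(q-1)^2}>-\frac{n^2}4,\tag{9}$$
where strictness uses $q\ne3$. The same bound holds on traceless symmetric tensors orthogonal to the TT tensors, since these form the image of the conformal Killing operator. The operator $P_0$ is $\Delta+2n$ on $H$-components and $\Delta-2\Lambda$ on $K$-components. Thus Lemma 5 proves (i).

Given $(f,j)$, introduce independent unknowns $\xi$ and $v$, standing for $Bh$ and $u+t/2$. Solve the following equations in order:
$$\begin{aligned}
&\text{(a)}&&P_0\xi=Bf-2(n+\Lambda)j,\\
&\text{(b)}&&(\Delta-2\Lambda)l^\circ=f_{KK}^\circ,\\
&\text{(c)}&&(\Delta+2n^2)t-4q\Lambda v=\operatorname{tr}f_{KK},\\
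&&&\Delta v-\tfrac{q-1}q\Delta_Kt=\operatorname{div}_Hj+\operatorname{div}_K\xi_K+\operatorname{div}_K\operatorname{div}_Kl^\circ,\\
&\text{(d)}&&(\Delta+2n)k=f_{HH}-4n(v-\tfrac t2)g_H,\\
&\text{(e)}&&\Delta b=j+\xi_H+\operatorname{div}_Hk-d_Hs,\\
&\text{(f)}&&(\Delta-2\Lambda)m=f_{HK}-2(n+\Lambda)d_Kb .
\end{aligned}$$

Equation (a) gives $\xi\in C^{2,\alpha}_\mu$. By stability, (9) and Lemma 5, equation (b) gives $l^\circ\in V^{-n/2}T+C^{3,\alpha}_\mu$, with $T$ as in (iii). Since $\operatorname{div}_KT=0$, the sources in (c) lie in $C^{0,\alpha}_\mu$.

On the eigenspace $\Delta_K=\lambda$, the operator in (c) is
$$\Delta_H+\begin{pmatrix}\lambda+2n^2&-4q\Lambda\\-\frac{q-1}q\lambda&\lambda\end{pmatrix}.$$
This matrix has the distinct eigenvalues
$$\Big(\sqrt{\lambda+n^2/4}\pm n\Big)^2-\frac{n^2}4,$$
which are the Kaluza–Klein masses found in [DFGHM]. They are at least $-n^2/4$, with equality only for the minus sign and $\lambda=3n^2/4$. By Lemma 5, $(t,v)$ is a fixed vector times $V^{-n/2}Y$, plus a term in $C^{2,\alpha}_\mu$. The first equation of (c) improves $t$ to $C^{3,\alpha}_{n/2}$.

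The operators in (d)–(f) are invertible at both weights $n/2$ and $\mu$. We obtain $U\in C^{3,\alpha}_{n/2}$ with the structure stated in (iii).

**Verification.** We must check that this $U$ solves the original system. Put $\eta=Bh-\xi$ and $z=u+t/2-v$. By (5) and (8), the two components of $L_0U$ are
$$f+4z(ng_H-\Lambda g_K)\qquad\text{and}\qquad j-\eta_H.$$
We also have
$$B\big(z(ng_H-\Lambda g_K)\big)=\tfrac12(n+\Lambda)(d_Kz-d_Hz).$$
Subtract (a) from (6), and the second equation of (c) from (7). With $\eta'=\eta_K-\eta_H$, the result is
$$(\Delta-2\Lambda)\eta'=2(n+\Lambda)\,dz,\qquad \Delta z=\operatorname{div}\eta'.$$
This system is elliptic, so $z$ and $\eta'$ are smooth and decay together with their derivatives. Taking the divergence of the first equation gives
$$(\Delta+2n)\Delta z=0.$$
Two applications of the maximum principle give $z=0$. Then $\eta_K=0$, by (9) and Lemma 5. Finally $\eta_H$ is a smooth radial vector field on $H$ with zero divergence, so it vanishes. Thus $L_0U=F$.

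**Uniqueness.** If $L_0U=0$, then (5)–(8) show that (a)–(f) hold with $f=j=0$, $\xi=Bh$ and $v=u+t/2$. Lemma 5 shows that the unknowns vanish one after another. ∎

### 3.4 Punctures

Let $N=n+q$ and let $\mathcal P\subset K$ be finite. Let $r$ be a weight that equals the distance to $\{o\}\times\mathcal P$ in $\mathbb H^n\times K$ near that set, is positive elsewhere, and is constant outside a small neighborhood of it.

Let $C^{i,\alpha}_{\nu,\gamma}$ consist of the tensors of size $O(r^{-\nu}V^{-\gamma})$, with derivatives and Hölder quotients measured at scale $r$. Thus each derivative costs a factor $r^{-1}$. Our $O(\cdot)$ notation will include such derivative bounds.

Proposition 4 remains true with solutions in $C^{3,\alpha}_{1/2,\,\cdot}$ and sources in $C^{1,\alpha}_{5/2,\,\cdot}$, part (iii) being read away from the punctures. Indeed, near a puncture each operator is a system in $N$ variables. On a small ball it is a small perturbation of the flat Laplacian in these norms. The Newtonian potential maps $O(r^{-5/2})$ to $O(r^{-1/2})$, so we can solve on such a ball and average to restore the symmetry. We then cut off and apply Proposition 4 to the remainder. Uniqueness persists because an $O(r^{-1/2})$ singularity of a homogeneous solution is removable.

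## 4. Linear theory on Schwarzschild space

In this section $N\ge4$ may be any integer greater than $n$. On $S=\mathbb R^2\times S^{N-1}$ let
$$g_S=w^2d\tau^2+w^{-2}dr^2+r^2\sigma,\qquad w^2=1-r^{2-N},\quad r\ge1.$$
Here $\sigma$ is the unit round metric and $\tau$ has period $4\pi/(N-2)$. The pair $(w,\frac{N-2}2\tau)$ is a system of polar coordinates on $\mathbb R^2$. The group $O(n)$ acts on the first factor of $\mathbb R^N=\mathbb R^n\times\mathbb R^{N-n}$. In this section, $C^{i,\alpha}_\nu$ refers to the weight $r^{-\nu}$.

On $\tau$-independent tensors, $\Delta$ is asymptotic to the flat Laplacian of $\mathbb R^N$. We use the standard theory of such operators ([LM, Ba], in its Hölder form):

> For $0<\nu<N-2$, the map $\Delta:C^{3,\alpha}_\nu\to C^{1,\alpha}_{\nu+2}$ is Fredholm. Its kernel does not depend on $\nu$, and its range is the $L^2$-annihilator of the kernel.

On functions and vector fields $\Delta=\nabla^*\nabla$, so it is an isomorphism by the maximum principle.

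It is also an isomorphism on our potentials. If $a=\phi\,d\tau\wedge\omega$ is in the kernel, we may take $\nu>(N-2)/2$ and integrate by parts to get $da=0$. Then $\phi$ is constant, and smoothness at $w=0$ forces $\phi=0$.

For $c\in\mathbb R^N$, let $X_c$ be the unique $O(2)$-invariant vector field with $\Delta X_c=0$ and $X_c-c=O(r^{-\nu})$. Put $z_c=\mathcal L_{X_c}g_S$. Then $Bz_c=0$ and $\Delta z_c=0$. Moreover $z_c\ne0$ for $c\ne0$, because a Killing field preserves $|\mathrm{Rm}|$ and hence $r$.

**Proposition 6.** *Every $O(2)$-invariant symmetric tensor $h\in C^{3,\alpha}_\nu$ with $\Delta h=0$ is traceless and equals $z_c$ for some $c\in\mathbb R^N$. It is $O(n)$-invariant exactly when $c\in\mathbb R^{N-n}$.*

Static perturbations were analyzed mode by mode in [IK]. We give a direct proof, using Israel's idea [I] of taking the lapse as a coordinate.

*Proof.* We may take $\nu=N-5/2$. The trace and divergence of $h$ are harmonic and decay, so they vanish. Hence $\operatorname{Ric}'(h)=0$.

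*Step 1: spherical TT components.* Let $T$ be a TT eigentensor of $\Delta_\sigma$. Its eigenvalue $\lambda$ is at least $2(N-1)$. For radial $\phi$,
$$\Delta(\phi\,r^2T)=\big(\Delta\phi+(\lambda-2N+4)r^{-2}\phi\big)r^2T.$$
By self-adjointness, the coefficient of $r^2T$ in $h$ solves the corresponding homogeneous scalar equation. The potential is positive, so this coefficient vanishes.

*Step 2: choice of gauge.* Write the $\tau\tau$ part of $h$ as $2\phi w^2d\tau^2$, and subtract $\mathcal L_{X_1}g_S$ with $X_1=\phi w\partial_w$. Then remove the mixed $w$–sphere part using a field $X_2$ tangent to the spheres, found by integrating in $w$ from $w=0$.

Both fields are smooth on $S$, because $\phi$ is even in $w$ and the mixed part is odd. Since $|\partial_w|=O(r^{N-1})$, both are $O(r^{3/2})$. The resulting tensor $h'=O(r^{1/2})$ is an infinitesimal Ricci-flat deformation within the class of metrics
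$$w^2d\tau^2+W^{-2}dw^2+\sigma_w.$$
The background has $W=\frac{N-2}2r^{1-N}$ and $\sigma_w=r^2\sigma$. Denote the variations by $\dot W$ and $\dot\sigma_w=r^2\kappa(w)$.

At $w=0$, a smooth invariant tensor restricts to a multiple of the metric on $\mathbb R^2$. Since $h'_{\tau\tau}=0$, this gives $\dot W=0$ there. By Step 1, each $\kappa(w)$ is orthogonal to the TT tensors.

*Step 3: the function $W$.* Let $\mathrm{II}=\frac W2\partial_w\sigma_w$ and $\mathsf H=\operatorname{tr}\mathrm{II}$. The static vacuum equations say that $w$ is harmonic for the spatial metric, and that the spatial Ricci tensor is $\nabla^2w/w$. The first statement and the Riccati equation give
$$\mathsf H=-W_w,\qquad \mathsf H_w=\Delta_{\sigma_w}(W^{-1})-\frac{|\mathrm{II}|^2}W-\frac{W_w}w.$$
Put $\Psi=W^{(N-2)/(N-1)}$. These equations combine to give
$$\Psi_{ww}-\frac{\Psi_w}w=\frac{N-2}{N-1}\,\frac\Psi W\Big(\frac{|\mathrm{II}^\circ|^2}W-\Delta_{\sigma_w}(W^{-1})\Big).$$
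On the background, $\mathrm{II}^\circ=0$ and $W$ is constant on spheres. The linearization is therefore
$$\dot\Psi_{ww}-w^{-1}\dot\Psi_w-(rW)^{-2}\Delta_\sigma\dot\Psi=0\quad\text{on }(0,1)\times S^{N-1}.$$
This equation is elliptic and has no zeroth-order term. We have $\dot\Psi=0$ at $w=0$, and $\dot\Psi=O(r^{2-N}r^{1/2})\to0$ as $w\to1$. The maximum principle gives $\dot W=0$.

*Step 4: the sphere metrics.* Now $\dot{\mathsf H}=0$, so $\partial_w\kappa$ is traceless. The Codazzi equation $\operatorname{div}\mathrm{II}-d\mathsf H=dW/w$ on the spheres shows that $\partial_w\kappa$ is divergence free. It is thus both TT and orthogonal to the TT tensors, so it vanishes.

Write $\kappa=\mathcal L_{X_3}\sigma+\psi\sigma$. The Gauss equation
$$\operatorname{Scal}_{\sigma_w}=\mathsf H^2-|\mathrm{II}|^2-2WW_w/w$$
shows that $\kappa$ preserves scalar curvature to first order. Hence $\Delta_\sigma\psi=(N-1)\psi$, and $\psi\sigma=-\nabla^2\psi$ is itself a Lie derivative. Altogether $h=\mathcal L_Xg_S$, with $X$ smooth, $O(2)$-invariant and $O(r^{3/2})$.

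*Step 5: the vector field.* We have $\Delta X=Bh=0$, so the flat Laplacian of each Cartesian component of $X$ is $O(r^{3/2-N})$. Thus $X=\Omega x+c+O(r^{7/2-N})$ for some matrix $\Omega$. Since $h$ decays, $\Omega$ is skew, so $\Omega x$ is a Killing field of $g_S$. The field $X-\Omega x-X_c$ is harmonic and decays, so it vanishes. Hence $h=z_c$. The last assertion follows because $c\mapsto z_c$ is injective and equivariant. ∎

By $O(N)$ symmetry we can choose a smooth compactly supported $\zeta(r)\ge0$ with $\int\zeta\langle z_c,z_e\rangle=\langle c,e\rangle$. Put
$$Z_c=\zeta z_c,\qquad \mathcal Z=\{Z_c:c\in\mathbb R^{N-n}\}.$$
We identify $Z$ with the pair $(Z,0)$. We have proved that, in our symmetry class,
$$\{U\in C^{3,\alpha}_{1/2}:U\perp\mathcal Z\}\times\mathcal Z\to C^{1,\alpha}_{5/2},\qquad(U,Z)\mapsto\Delta U-Z\tag{10}$$
is an isomorphism.

From now on $g_S$ is rescaled to have horizon radius $\varepsilon$. We keep $X_c$ asymptotic to $c$ and set $Z_c=\zeta(r/\varepsilon)z_c$. Then
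$$X_c=c+O(|c|\varepsilon/r),\qquad z_c=O(|c|\varepsilon/r^2),\qquad\int\langle Z_c,z_e\rangle=\varepsilon^{N-1}\langle c,e\rangle.\tag{11}$$
We give $\mathcal Z$ the norm of $C^{1,\alpha}_{5/2}$. By scale invariance, the norm of the inverse of (10) is independent of $\varepsilon$.

## 5. Gluing

Let $N=n+q$ and $\beta=4\pi\varepsilon/(N-2)$, and let $\mathcal P\subset K$ be any finite set. In normal coordinates $x\in\mathbb R^n\times T_yK$ about $(o,y)$, for $y\in\mathcal P$, we have
$$g_0=d\tau^2+|dx|^2+O(r^2),\qquad A_0=O(r),$$
$$g_S=d\tau^2+|dx|^2+O\big((\varepsilon/r)^{N-2}\big)\quad\text{for } r\ge2\varepsilon.$$

Let $\chi$ be a fixed cutoff function of $r/\sqrt\varepsilon$, equal to $0$ for $r\le\sqrt\varepsilon$ and to $1$ for $r\ge2\sqrt\varepsilon$. We call the region in between the *neck*. Form $M$ by replacing each tube $\{r\le\sqrt\varepsilon\}$ with the corresponding part of $S$. Take as reference pair
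$$g_\varepsilon=\chi g_0+(1-\chi)g_S,\qquad A_\varepsilon=\chi A_0.$$

Let $L_\varepsilon=\mathcal F'(0)$, and let $\mathcal Z\cong\bigoplus_{y\in\mathcal P}T_yK$ be the sum of the spaces defined in §4. On $M$, where $r\ge\varepsilon$, define
$$\mathcal Y=C^{1,\alpha}_{5/2,\mu},\qquad\mathcal X=\{U\in C^{3,\alpha}_{1/2,n/2}:\ L_\varepsilon U\in\mathcal Y,\ U\perp\mathcal Z\}.$$
We give $\mathcal X$ the graph norm. Constants below are independent of small $\varepsilon$. When $\mathcal P=\{y\}$, they are also independent of $y$.

**Lemma 7.** *The map $\mathcal X\times\mathcal Z\to\mathcal Y$, $(U,Z)\mapsto L_\varepsilon U-Z$, has a uniformly bounded inverse. So does $P_{g_\varepsilon}:C^{3,\alpha}_{1/2,\gamma}\to C^{1,\alpha}_{5/2,\gamma}$, for $\gamma=n/2$ and $\gamma=\mu$.*

*Proof.* Choose cutoffs $\chi_S$ and $\chi_0$ that are functions of $\log r/\log\varepsilon$, such that:

- $\chi_S=1$ for $r\le2\sqrt\varepsilon$, and $\chi_S=0$ for $r\ge\varepsilon^{1/4}$;
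- $\chi_0=1$ for $r\ge\sqrt\varepsilon$, and $\chi_0=0$ for $r\le\varepsilon^{3/4}$.

Their commutators with our operators have norm $O(1/|\log\varepsilon|)$. By the expansions above and the bound $dA_\varepsilon=O(1)$, the operator $L_\varepsilon-\Delta_{g_S}$ has norm $o(1)$ on $\operatorname{supp}\chi_S$. Likewise $L_\varepsilon-L_0$ has norm $o(1)$ on $\operatorname{supp}\chi_0$. All these errors are supported in $\{r\le\varepsilon^{1/4}\}$, where the weight $V$ is irrelevant.

Given $F\in\mathcal Y$, solve $\Delta U_S-Z=(1-\chi)F$ by (10), and solve $L_0U_0=\chi F$ by §3.4. Then
$$\|L_\varepsilon(\chi_SU_S+\chi_0U_0)-Z-F\|_{\mathcal Y}=o(1)\|F\|_{\mathcal Y}.$$
A Neumann series gives a uniformly bounded right inverse.

Applying the two model estimates to $(\chi_SU,Z)$ and to $(1-\chi_S)U$ gives
$$\|U\|+\|Z\|\le C\|L_\varepsilon U-Z\|+o(1)\|U\|.$$
This proves injectivity. The proof for $P_{g_\varepsilon}$ is the same, without $\mathcal Z$. ∎

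**Proposition 8.** *For small $\varepsilon$ there is a unique $(U,Z)\in\mathcal X\times\mathcal Z$ of norm at most $\varepsilon^{5/8}$ with $\mathcal F(U)=Z$. Its norm is $O(\varepsilon^{3/4})$. If $Z=0$, then $(g,dA)$ is a static filling.*

*Proof.* The error $\mathcal F(0)$ is supported in the necks, where it is $O(r^{-1})$. Hence $\|\mathcal F(0)\|_{\mathcal Y}\le C\varepsilon^{3/4}$.

Let $Q(U)=\mathcal F(U)-\mathcal F(0)-L_\varepsilon U$. Every term of $Q$ is at least quadratic in $U$. Since $dA_\varepsilon=O(1)$, every term costs at most $r^{-2}$ in derivatives. Using $r\ge\varepsilon$ and $V^{-n}\le V^{-\mu}$, we get on the stated ball
$$\|Q(U)-Q(U')\|_{\mathcal Y}\le C\varepsilon^{-1/2}\big(\|U\|+\|U'\|\big)\|U-U'\|.$$
Lemma 7 and the contraction principle give the first two assertions. In particular,
$$h=O(\varepsilon^{3/4}r^{-1/2}V^{-n/2})=O(\varepsilon^{1/4}).\tag{12}$$
So $g$ is a complete metric. Also $P_g-P_{g_\varepsilon}$ has norm $O(\varepsilon^{1/4})$, so $P_g$ is uniformly invertible at both weights.

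By (3) and Schauder estimates, $\xi\in C^{3,\alpha}_{1/2,n/2}$. Since $B_gZ$ has compact support, uniqueness gives
$$\xi=P_g^{-1}B_gZ\in C^{3,\alpha}_{1/2,\mu}.\tag{13}$$
If $Z=0$, then $\xi=0$ and (1) holds. Smoothness follows by applying elliptic regularity alternately to $dE=d^*E=0$ and to the gauge-fixed Einstein equation. ∎

Estimate (12) gives the localization statements in Theorems 1 and 2. It remains to arrange that $Z=0$.

**Proof of Theorem 2(a).** The construction commutes with the isometries of $K$ that preserve $\mathcal P$. By uniqueness, $(U,Z)$ is invariant under them. The component of $Z$ in $T_yK$ is therefore fixed by the stabilizer of $y$, so it vanishes. ∎

**Proof of Theorem 2(b).** Impose in addition invariance under $\Gamma=O(p+1)\times O(q-p)$. Put $N=n+q-p\ge4$ and $\beta=4\pi\varepsilon/(N-2)$. Let $r$ be the distance to $\{o\}\times S^p$. In Fermi coordinates,
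$$g_0=d\tau^2+|dx|^2+g_{S^p}+O(r^2),\qquad x\in\mathbb R^N.$$
Glue in $g_S+g_{S^p}$ in place of $g_S$.

In the tube, invariant vector fields and potentials have no $S^p$ components. Invariant symmetric tensors have the form $h_1+\phi\,g_{S^p}$, where $h_1$ has no $S^p$ components. All coefficients depend only on $x$. Thus §3.4 applies with this value of $N$.

On the inner model, $\Delta(h_1+\phi g_{S^p})=\Delta h_1+(\Delta\phi)g_{S^p}$. The scalar Laplacian is invertible, and no nonzero $c\in\mathbb R^{q-p}$ is fixed by $O(q-p)$. So Lemma 7 holds with $\mathcal Z=0$.

The only new term in $\mathcal F(0)$ comes from the Ricci tensor of $S^p$. It is $O(1)$ on $\{r\le2\sqrt\varepsilon\}$, so its norm is $O(\varepsilon^{5/4})$. The proof of Proposition 8 now gives the filling. ∎

## 6. Proof of Theorem 1

Fix a small $\varepsilon$, and apply Proposition 8 with $\mathcal P=\{y\}$ for each $y\in K$. We obtain $U_y$ and $Z_{c(y)}$, with $c(y)\in T_yK$. We must find a zero of $c$. We use a variational Lyapunov–Schmidt reduction (compare [AM]).

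### 6.1 Dependence on $y$

For $y$ near a given $y_0$, choose a smooth family of $O(n)$-equivariant diffeomorphisms $\psi_y$ of $\mathbb H^n\times K$, with $\psi_{y_0}=\mathrm{id}$, such that:

- $\psi_y$ preserves the projection to $\mathbb H^n$ and is the identity for $\rho\ge1$;
- on a fixed ball, $\psi_y$ carries normal coordinates at $(o,y_0)$ to normal coordinates at $(o,y)$.

Such a family is obtained by cutting off in $\rho$ a suitable isotopy of $K$.

These maps identify the glued manifolds, and also the spaces $\mathcal X$, $\mathcal Y$ and $\mathcal Z$. The reference pair becomes $(\chi\psi_y^*g_0+(1-\chi)g_S,\ \chi A_0)$. The map $\mathcal F_y(U)\in\mathcal Y$ is then smooth in $(y,U)$, and it depends on $y$ only in $\{\rho\le1\}$.

A dot will denote the derivative at $y_0$ along a unit vector $e$. Since $\mathcal F_y(0)$ is supported in the neck for every $y$, the estimates of §5 give
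$$\|\dot{\mathcal F}(U)\|_{\mathcal Y}\le C(\varepsilon^{3/4}+\|U\|).$$
By the implicit function theorem, $U_y$ and $c(y)$ are smooth in $y$, and
$$\|\dot U\|_{\mathcal X}\le C\varepsilon^{3/4}.\tag{14}$$

By (13), $\mathcal R=\frac12(Z-\mathcal L_\xi g)=O(V^{-\mu})$. The volume element grows like $V^n$, and $\dot g=O(V^{-n/2})$. So the integral
$$\theta(e)=\int_M\langle\hat{\mathcal R},\dot g\rangle\,dv_g$$
converges, uniformly in $y_0$ and $e$.

### 6.2 The quantity $\theta$ detects the obstruction

**Lemma 9.** *With $c=c(y_0)$,*
$$2\theta(e)=-\varepsilon^{D-2}\big(\langle c,e\rangle+O(\varepsilon^{1/4})|c|\big).$$

*Proof.* The vector field $\Xi=\dot\psi$ has compact support, and it equals $e+O(r)$ near the puncture. We have $\dot g=\chi\mathcal L_\Xi g_0+\dot h$.

Put $X'=\chi\Xi+(1-\chi)X_e$. The tensor $\mathcal L_{X'}g_\varepsilon$ equals $\mathcal L_\Xi g_0$ for $r\ge2\sqrt\varepsilon$, and it equals $z_e$ for $r\le\sqrt\varepsilon$. On the neck it is $O(1)$, because $X'=e+O(\sqrt\varepsilon)$ there. By (12) and (14), the tensor $k'=\dot g-\mathcal L_{X'}g$ therefore satisfies
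$$\|k'+(1-\chi)z_e\|_{C^{2,\alpha}_{3/2,n/2}}\le C\varepsilon^{3/4}.$$
Since $B_{g_S}z_e=0$, estimates (11) and (12) then give
$$\|B_gk'\|_{C^{1,\alpha}_{5/2,n/2}}\le C\varepsilon^{3/4}.$$

Set $X''=P_g^{-1}B_gk'$ and $k=k'-\mathcal L_{X''}g$. Then $B_gk=0$ and $k=O(V^{-n/2})$. On the support of $Z_c$ we have
$$k=-z_e+O(\varepsilon^{-3/4}).$$

Now integrate by parts twice, using first $\operatorname{div}\hat{\mathcal R}=0$ and then $\operatorname{div}\hat k=0$:
$$2\theta(e)=\int\langle2\mathcal R,\hat k\rangle=\int\langle Z_c-\mathcal L_\xi g,\hat k\rangle=\int\langle Z_c,\hat k\rangle.$$
The boundary terms are $O(V^{n-\mu-n/2})=O(V^{-\delta})$, so they vanish at infinity.

The tensor $Z_c$ has size $O(|c|/\varepsilon)$ on a set of volume $O(\varepsilon^D)$, and $z_e$ is traceless. The lemma now follows from (11) and (12). ∎

### 6.3 The renormalized action

**Lemma 10.** *For fixed $\varepsilon$ there are smooth functions $\tilde I_R$ on $K$ such that $d\tilde I_R(e)\to-\theta(e)$ as $R\to\infty$, uniformly in $y_0$ and $e$.*

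*Proof.* For $R>1$ let
$$I_R(y)=\int_{\{\rho\le R\}}\big(\operatorname{Scal}_g+(n+\Lambda)|E|^2\big)\,dv_g,$$
evaluated on the pair constructed at $y$. Since $d^*E=0$, the first variation formula gives
$$dI_R(e)=-\int_{\{\rho\le R\}}\langle\hat{\mathcal R},\dot g\rangle+\int_{\{\rho=R\}}\Big((\operatorname{div}\dot g-d\operatorname{tr}\dot g)(\mathbf n)+2(n+\Lambda)\langle\iota_{\mathbf n}E,\dot A\rangle\Big),$$
where $\mathbf n$ is the outward unit normal.

Expand the boundary integral about the vacuum. It equals
$$b^1_R(\dot U)+b^2_R(U,\dot U)+O(e^{nR}e^{-3nR/2}),$$
where $b^1_R$ is linear, $b^2_R$ is bilinear, and neither depends on $y$. Apply Proposition 4(iii) to $U$ and $\dot U$, cut off to the end. This gives
$$b_R^2(U,\dot U)=b^2_R(U^\flat,\dot U^\flat)+O(e^{-\delta R}).$$

We claim that $b^2_R$ is symmetric on leading terms. Its integrand is a sum of complete contractions of its two arguments with $g_0$, $\mathrm{vol}_H$ and $d\rho$, containing at most one derivative in total. Indices tangent to $K$ can only be contracted with each other.

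Take two leading terms, with data $(Y,T)$ and $(Y',T')$. Every term involving both a function and a TT tensor integrates to zero over $K$. The remaining integrals are multiples of
$$\int_KYY',\qquad\int_K\langle dY,dY'\rangle,\qquad\int_KY\Delta_KY',\qquad\int_K\langle T,T'\rangle.$$
Each of these is symmetric, which proves the claim.

It follows that
$$\tilde I_R(y)=I_R(y)-b^1_R(U_y)-\tfrac12b^2_R(U^\flat_y,U^\flat_y)$$
has the required property. ∎

### 6.4 Conclusion

Since $K$ is compact, each $\tilde I_R$ has a critical point $y_R$. By Lemma 10, $\sup_{|e|=1}|\theta(e)|$, evaluated at $y_R$, tends to zero as $R\to\infty$. For small $\varepsilon$, Lemma 9 bounds this supremum below by $\frac14\varepsilon^{D-2}|c(y_R)|$. Hence $c(y_R)\to0$.

Since $c$ is continuous, it vanishes at any limit point $y_\varepsilon$ of the $y_R$. Proposition 8, applied with $\mathcal P=\{y_\varepsilon\}$, gives the filling of Theorem 1. ∎
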